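# Semistable reduction for K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every K3 surface over a henselian discretely valued field acquires a Kulikov model over a finite extension. There is no restriction on the residue characteristic or on the degree. The Néron–Ogg–Shafarevich criterion for K3 surfaces follows, as does the non-degeneration conjecture of Rudakov, Zink and Shafarevich.

## 1. Results

Stix [St] uses logarithmic geometry to prove semistable reduction for curves and to read the reduction of a curve from its monodromy. For surfaces in positive residue characteristic, semistable reduction is open. We prove it for K3 surfaces.

A *Kulikov model* of a K3 surface $X$ over a discrete valuation ring is a regular, proper, flat algebraic space with generic fibre $X$ and trivial relative dualizing sheaf, whose geometric special fibre is reduced with simple normal crossings.

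**Theorem A.** *Let $\mathcal O$ be a henselian discrete valuation ring with fraction field $K$ and residue characteristic $p>0$. Every K3 surface over $K$ has a Kulikov model over the valuation ring of some finite extension of $K$.*

The field $K$ may have characteristic $0$ or $p$. The conclusion is Assumption $(\star)$ of Liedtke and Matsumoto [LM]. The results proved under that assumption in [LM] and [CLL], and Taelman's Honda–Tate theorem for K3 surfaces [Ta], therefore hold unconditionally.

**Corollary B.** *Suppose that $K$ has characteristic $0$ and perfect residue field. Let $X/K$ be a K3 surface and $\ell\ne p$. Then $X$ has potentially good reduction if and only if inertia has finite image on $H^2(X_{\bar K},\mathbb Q_\ell)$. If inertia acts trivially, $X$ has good reduction over a finite unramified extension.*

**Corollary C** (conjectured in [RZS]). *Let $\kappa$ be algebraically closed of characteristic $p$. A K3 surface over $\kappa((\pi))$ of height greater than $2$ has potentially good reduction.*

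### Previous results

- In residue characteristic $0$ the theorem is due to Kulikov and Persson–Pinkham.
- Maulik [Mau] and Matsumoto [Mat] proved it when $X$ has an ample class $L$ with $p>L^2+4$.
- Supersingular K3 surfaces in equal characteristic have potentially good reduction. This is proved in [RZS] for $p\ge5$ and in [BL] for $p=3$.
- Bragg and Yang [BY] reduced the potential good reduction criterion to the Hecke orbit conjecture, for $p>2$ and surfaces with a line bundle of degree prime to $p$. D'Addezio and van Hoften [DvH] then proved that conjecture for $p>2$.

For infinite monodromy, I know of no earlier general result beyond the range $p>L^2+4$. For finite monodromy, the new cases include $p=2$ and surfaces with no line bundle of degree prime to $p$.

### Method

We do not modify a given model of $X$. We construct enough log smooth families to cover an integral toroidal compactification of the period space, and then apply the complex Torelli theorem.

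At the boundary (§§4–5) we build Kulikov surfaces with prescribed periods in mixed characteristic, smooth them, and prove that the resulting period maps are finite. This builds on the complex theory of [Fr, FS, GHK, AE] and on the log deformation theory of Kawamata–Namikawa and Nakkajima [Na].

It follows that the locus not yet covered is complete. In §6 we show that it is empty. The use of moduli of sheaves to realize Hecke correspondences is an idea of [BY]. The use of Hasse invariants on a complete locus goes back to Oort and Chai.

## 2. Conventions and quoted results

Put $k=\bar{\mathbb F}_p$ and $W=W(k)$. Identify an algebraic closure of $W[1/p]$ with $\mathbb C$. A subscript $\eta$ denotes the generic fibre over $W$.

An *extension* of a valuation ring $V$ is a valuation ring that dominates $V$ and has algebraically closed fraction field. After extension, a $V$-point lifts along any proper surjection, and along any flat map whose image contains its centre.

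For a ring $B$, an element $t\in B$ and $n\ge1$, put
$$\mathfrak A_{B,t}=\big[\operatorname{Spec}B[x_1,\dots,x_n]/(x_1\cdots x_n-t)\,\big/\,\mathbb G_m^{n-1}\big].$$
A map to this stack consists of $n$ line bundles with sections $(\mathcal O_i,s_i)$ and a trivialization of $\bigotimes\mathcal O_i$ taking $\prod s_i$ to $t$.

A *log K3 family over $(B,t)$* is a proper, finitely presented algebraic space of relative dimension two, with trivial dualizing sheaf and a smooth map to some $\mathfrak A_{B,t}$. It is smooth where $t$ is invertible.

We use the following fact from [De]. Let $Y$ be proper with $h^1(\mathcal O_Y)=0$ and $h^0(\mathcal O_Y)=h^2(\mathcal O_Y)=1$. In a deformation of $Y$ over a complete local ring, the locus where a line bundle $E$ on $Y$ extends is defined by one equation $f_E$.

### Shimura varieties

Fix $d\geq 1$ and let $M=U^2\oplus E_8(-1)^2\oplus\langle-2d\rangle$. Replacing the last summand by $-\left(\begin{smallmatrix}2d&1\\1&2p\end{smallmatrix}\right)$ gives a lattice $\widetilde M\supset M$ which is unimodular at $p$. Fix a prime $\ell\nmid 2dp(4dp-1)$.

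Let $\widetilde S$ be the smooth canonical model over $W$ of the GSpin Shimura variety of $\widetilde M$, with principal level $\ell$ [KM; AGHM, §4]. Let $S$ be its normalization in the Shimura variety of $M$. Then $S$ is normal, flat of relative dimension $19$, and finite over $\widetilde S$.

Both schemes carry the Kuga–Satake abelian scheme $\mathcal A$ and the ample Hodge line bundle $\omega$. For each prime $q\ne p$ they carry lisse sheaves $\mathbb V_q$ and $\widetilde{\mathbb V}_q$, with fibres $M\otimes\mathbb Z_q$ and $\widetilde M\otimes\mathbb Z_q$ respectively.

**(S1) Period maps** (the Torelli theorem, surjectivity of periods, and descent [MP1]). A geometric point $x$ of $S_\eta$ determines a primitively quasi-polarized K3 surface $(X_x,L_x)$ of degree $2d$. Every such surface occurs on every connected component.

A family of such surfaces over a connected $W[1/p]$-scheme, with constant $R^2f_*\mu_\ell$, has a finite nonempty set of period maps to $S_\eta$, compatibly with pullback. They pull $\mathbb V_q$ back to primitive cohomology. Their values at a point are all the $x$ that represent the fibre. For a family étale over the moduli stack, they are étale.

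**(S2) Primitive polarizations in characteristic $p$** [MP1, KM, IIK]. On a finite étale cover of the $W$-smooth locus of the stack of *primitively* quasi-polarized K3 surfaces, the period map extends to a quasi-finite map to $\widetilde S$. This locus contains all surfaces of finite height. The Tate conjecture holds for K3 surfaces.

**(S3) Compactifications** [MP2, especially Theorem 4.1.5 and §5]. There is a normal projective minimal compactification $S^{\min}$. Its boundary has relative dimension at most one, and a power of $\omega$ extends to an ample bundle on it.

For every sufficiently fine smooth projective cone decomposition $\Sigma$ there is a normal projective toroidal compactification $S^\Sigma$, with the following properties.

(a) In the strict henselization at a point of a stratum of codimension $r$, the boundary is $u_1\cdots u_r=0$. The monodromy of $\mathbb V_\ell$ on its complement is the Kummer character of $(u_1,\dots,u_r)$, followed by an injection of $\mathbb Z_\ell(1)^r$. In particular, a trait with generic point in $S$ has its closed point in $S$ if and only if its inertia acts finitely.

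(b) A connected stratum $D$ of codimension one is of one of two kinds.

- *Type III:* $D$ is a split torus of rank $18$ over a finite normal extension of $W$.
- *Type II:* $D$ is finite over a torsor under an abelian scheme over a smooth modular curve, namely the corresponding stratum for $\widetilde S$. In particular, $D$ is proper over the affine $j$-line.

Neither kind contains a complete rational curve.

### Heights

There are closed subsets $\widetilde S_k=\widetilde S_1\supset\dots\supset\widetilde S_{12}$ such that $\widetilde S_{h+1}$ is the zero set in $\widetilde S_h$ of a section of a positive power of $\omega$. We recall the construction (compare [Og, GK]), to show that it allows $p=2$.

The crystalline realization $(H,\Phi)$ on $\widetilde S_k$ is self-dual of rank $22$, with Hodge slopes $0,1,\dots,1,2$ [AGHM, §4]. Work over the perfection and put $H'=\Phi^{-1}(pH)$, so that $H/H'=\omega^{-1}$.

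Inductively, on $\widetilde S_h$ the operator $\Phi_h=p^{1-h}\Phi^h$ preserves $H$ and $H'$. It therefore induces a section of $\omega^{p^h-1}$, whose zero set we call $\widetilde S_{h+1}$. There $\Phi_h(H)\subset H'$. Since $\Phi_{h+1}=(\Phi/p)\Phi_h=\Phi_h(\Phi/p)$, the induction continues.

On $\widetilde S_h\smallsetminus\widetilde S_{h+1}$ the smallest slope is $1-1/h$, and self-duality forces $h\le11$. We call $h$ the *height*. It is determined by the Newton polygon of $\mathcal A$. The set $\widetilde S_{12}$ is the *supersingular locus*, where Frobenius has finite order on $\widetilde{\mathbb V}_q$. Write $S_h$ for the preimage of $\widetilde S_h$ in $S$, and $S^{ss}=S_{12}$.

**Lemma 2.1.** *A map from a smooth connected $k$-curve to $\widetilde S_k$, along which $\widetilde{\mathbb V}_\ell$ has finite monodromy, is constant or has supersingular image.*

*Proof.* After a finite cover, the Tate module of $\mathcal A$ is constant. The map then extends to the complete curve, and all closed fibres have the same Newton polygon. If the height is finite, a power of the ample bundle $\omega$ has a nowhere vanishing section on that curve. So the map is constant. ∎

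## 3. Flops

The following is a standard construction; compare [LM, §4].

**Lemma 3.1.** *Let $B$ be a complete regular local ring with algebraically closed residue field. Let $\mathcal Y/B$ be a smooth proper family of surfaces with closed fibre $Y$. Assume that $\dim B=1$ or that $H^2(Y,\mathcal O_Y)=0$. Let $H$ be a line bundle that is nef and big on the generic fibre.*

*After finitely many flops, $H$ is nonnegative on every $(-2)$-curve of $Y$. Each flop preserves $Y$ and changes $\mathcal Y$ only along the deformations of an $H$-negative $(-2)$-curve.*

*Proof.* Suppose $H\cdot C<0$ for a $(-2)$-curve $C$. The contraction of $C$ extends to the family. For $\dim B=1$ this is Artin's contraction theorem. In the other case, lift the line bundle that defines the contraction.

By [Ar], the contracted family is locally $xy=(z-a)(z-b)$ with $a,b\in B$, and $\mathcal Y$ is the blow-up of $(x,z-a)$. Here $a\ne b$, since $C$ does not deform to the generic fibre. Blow up $(x,z-b)$ instead. This replaces $H|_Y$ by $H|_Y+(H\cdot C)C$.

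The degree of $H|_Y$ against a fixed ample class decreases. It stays positive, because a multiple of $H$ is effective. So the process stops. ∎

## 4. Kulikov surfaces in mixed characteristic

Throughout §§4–5, fix a connected stratum $D\subset S^\Sigma$ of codimension one, and a component $D_{\mathbb C}$ of its geometric generic fibre.

### 4.1. A complex model

Take an algebraic curve through a point of $D_{\mathbb C}$ and a very general point of $S_{\mathbb C}$. The associated K3 surface has geometric generic Picard rank one.

After base change, it has a projective minimal model whose central fibre has simple normal crossings, except for rational double points off the double locus. After further base change, simultaneous resolution and projective toric subdivision give a Kulikov model [Kaw; LM, §3.1].

Let $Y^0=\bigcup_{i=1}^nY_i$ be its central fibre. Put $C_{ij}=Y_i\cap Y_j$, viewed as a divisor on $Y_i$, and $\partial Y_i=\sum_{j\neq i}C_{ij}\in|-K_{Y_i}|$.

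- In type III, the $Y_i$ are rational, each $\partial Y_i$ is a cycle of rational curves, and the dual complex is a sphere.
- In type II, the $Y_i$ form a chain glued along copies of an elliptic curve. The ends are rational. The other components are elliptic ruled, with two disjoint sections as boundary.

Let $\widetilde\Lambda\subset\bigoplus\operatorname{NS}(Y_i)$ be the primitive sublattice of classes whose degrees agree on every double curve. Let $\xi_i\in\widetilde\Lambda$ be the class of $\mathcal O(Y_i)$. It restricts to $C_{ji}$ on $Y_j$ and to $-\partial Y_i$ on $Y_i$. The span $\Xi$ of the $\xi_i$ lies in the radical of the intersection form. Put $\Lambda=\widetilde\Lambda/\Xi$.

Extend the polarization to the Kulikov model, obtaining a class $L\in\widetilde\Lambda$ with $L^2=2d$. An ample bundle on the projective model gives a class
$$H\in\mathbb Z_{>0}L+\Xi.$$
This class is *admissible*: on each component it is nef and big, and it has degree zero only on $(-2)$-curves disjoint from the boundary. We call such curves *interior*. Admissibility is an open condition in families.

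### 4.2. Prescribing the periods

In type III let $\mathbb G=\mathbb G_{m,W}$. In type II let $\mathbb G$ be the universal elliptic curve over a connected component of the modular curve $Y(\ell)_W$. We write $\mathbb G$ additively.

**Lemma 4.1.** *There is a family of Kulikov surfaces of constant combinatorial type over a smooth irreducible $W$-scheme $T$, having $Y^0$ as a fibre. There is also a map*
$$\psi:T\to\operatorname{Hom}(\widetilde\Lambda,\mathbb G)$$
*which is smooth, has connected fibres, and has a section. Over any local base mapping to $T$, a class $E\in\widetilde\Lambda$ comes from a line bundle if and only if $\psi(E)=0$, and this bundle is unique. The fibres have $h^1(\mathcal O)=0$ and trivial dualizing sheaf.*

*Proof. Type III.* After blowing up nodes of its boundary, $Y_i$ becomes a surface $Y_i'$ obtained from a toric pair by successive blow-ups at smooth boundary points [GHK].

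Mark a smooth boundary point $p_C$ on each boundary component $C$. An orientation of the sphere identifies $\operatorname{Pic}^0(\partial Y_i')$ with $\mathbb G_m$. Define
$$\varphi_i:\operatorname{Pic}(Y_i')\to\mathbb G_m,\qquad E\mapsto E|_{\partial Y_i'}\otimes\mathcal O\Big(-\sum_C(E\cdot C)\,p_C\Big).$$

The marked points on the toric pair form a torsor under a product of copies of $\mathbb G_m$. The quotient of this product by the acting torus is $\operatorname{Hom}(\operatorname{Pic},\mathbb G_m)$, and the quotient map splits. The value of $\varphi_i$ on an exceptional class is the position of its centre relative to the marked point.

Thus $\operatorname{Hom}(\operatorname{Pic}Y_i',\mathbb G_m)$ carries a family of marked pairs with tautological $\varphi_i$, which contains every marked pair with this toric model. Contract the added boundary curves, and glue the components by matching nodes and marked points.

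*Type II.* Identify each double curve with $\mathbb G$, in such a way that the rulings induce translations. Let $\varphi_i:\operatorname{NS}(Y_i)\to\mathbb G$ be restriction to the right boundary minus restriction to the left boundary, normalized to degree zero using the origin. Again $\operatorname{Hom}(\operatorname{NS}Y_i,\mathbb G)$ carries a family with tautological $\varphi_i$, built as follows.

- An end is a blow-up of $\mathbb P^2$ or of a rational ruled surface. A degree three bundle on $\mathbb G$ gives the plane. Two degree two bundles $E_1,E_2$ give the ruled surface $\mathbb P(g_*E_2)$, where $g:\mathbb G\to\mathbb P^1$ is defined by $E_1$.
- A middle component is a blow-up of $\mathbb P(\mathcal O\oplus E)$. The bundle $E$, and the translation between the two boundary identifications, prescribe $\varphi_i$ on a section and on a fibre.
- The centres of the blow-ups prescribe $\varphi_i$ on the exceptional classes.

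*Both types.* Let $T$ be the product of these parameter spaces over the base of $\mathbb G$, and put $\psi=\sum\varphi_i|_{\widetilde\Lambda}$. This is a split surjection with connected kernel, because $\widetilde\Lambda$ is primitive.

Line bundles on the glued surface are obtained by patching. In type III the obstruction lies in $H^2(S^2,\mathbb G_m)$ and equals $\sum\varphi_i(E)$. Uniqueness follows from $H^1(S^2,\mathbb G_m)=0$. In type II, adjust by $\operatorname{Pic}^0$ of the middle components from left to right. These adjustments are unique, and the remaining obstruction is $\sum\varphi_i(E)$.

Uniqueness over the dual numbers gives $h^1(\mathcal O)=0$. The dualizing sheaf has class zero, so it is trivial. ∎

### 4.3. Input from complex Hodge theory

We use the following results from [Fr, Theorem 5.10], [FS] and [AE, §§3–4, especially Theorem 4.16].

A complex fibre $Y$ is the central fibre of a Kulikov degeneration if and only if $\psi(\Xi)=0$. In that case the smoothing component of its Kuranishi space is smooth. The logarithm of monodromy has the form $x\mapsto(x\cdot\lambda)\delta-(x\cdot\delta)\lambda$ with $\delta$ primitive and isotropic. Let $J$ be $\mathbb Z\delta$ in type III, and the saturation of $\mathbb Z\delta+\mathbb Z\lambda$ in type II.

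Then $\Lambda=\{\delta,\lambda\}^\perp/J$. In particular $\Lambda$ is free, of rank $19$ in type III and $18$ in type II. The only relation among the $\xi_i$ is $\sum\xi_i=0$. The boundary divisor of the unpolarized period space in the direction of the monodromy is $\operatorname{Hom}(\Lambda,\mathbb G)_{\mathbb C}$, and the limit of the period map is $\psi(Y)$.

Modify $L$ by an element of $\Xi$ so that $L=mL'$, with $L'$ primitive in $\Lambda$. By the exponential sequence, a line bundle on $Y^0$ extends to the degeneration as soon as some power does. Since the polarization is primitive, $\psi(Y^0)(L')$ has exact order $m$. Note that $p$ may divide $m$.

Let $P\subset\operatorname{Hom}(\Lambda,\mathbb G)$ be the component through $\psi(Y^0)$ of the closure of the characteristic zero locus where $\psi(L')$ has exact order $m$.

- In type III, $P$ is a torus over $W[\zeta_m]$.
- In type II, $P$ is an abelian scheme over a modular curve with Drinfeld $\Gamma_1(m)$-structure.

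So $P$ is regular [KaM, Theorem 5.1.1], of relative dimension $18$. A section of $\psi$ gives a family $(Y_b)$ over $\operatorname{Hom}(\Lambda,\mathbb G)$, and in particular over $P$. Let $P_{\mathbb C}$ be the geometric component of $P_\eta$ through $\psi(Y^0)$.

**Lemma 4.2.** *There is a finite étale surjection $\theta:D_{\mathbb C}\to P_{\mathbb C}$, compatible with $j$-invariants in type II, with the following property. Let $b\in P_{\mathbb C}$, and take a Kulikov smoothing of $(Y_b,L)$ over $\mathbb C[[t]]$ with $L$ nef on the generic fibre. Then $L$ is primitive on that fibre. Each point of $\theta^{-1}(b)$ is the limit of one of its period maps, after adjoining a root of $t$.*

*Proof.* The polarized period domain is the orthogonal complement of $L$ in the unpolarized one. It meets the boundary divisor in the component $P_{\mathbb C}$ of $\{\psi(L)=0\}$. The stratum $D_{\mathbb C}$ is the cover of $P_{\mathbb C}$ defined by the level structure. Its deck transformations come from changes of marking that fix $L$.

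Since smoothing components are smooth, the data $(H^2(Y_t,\mathbb Z),\text{monodromy},L)$, with the identification of $\Lambda$, are locally constant on $\psi^{-1}(P_{\mathbb C})\subset T_{\mathbb C}$. This set is connected and contains $Y^0$. So every smoothing in question has the same data as our original degeneration, and its limit period is $b$. Artin approximation reduces formal smoothings to convergent ones. ∎

### 4.4. Smoothing

**Proposition 4.3.** *Let $b\in P(k)$. There are a complete regular local $W$-algebra $R$ of dimension $20$, an element $t$ with $R/t=\widehat{\mathcal O}_{P,b}$, and a log K3 family over $(R,t)$ with a line bundle $L$, such that:*

1. *over a dense open subset of $\{t=0\}$ it is the family constructed above;*
2. *over $\{t\ne0\}$ it is a family of K3 surfaces on which $L$ is nef and big.*

*Proof.* Let $B$ be the completed local ring of $\operatorname{Hom}(\Lambda,\mathbb G)$ at $b$, and let $Y_B$ be the family over it.

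*Step 1: making $H$ admissible.* The class $H$ is admissible at the generic point of $T$. Hence on each component of every fibre, a multiple of $H$ is effective. Also $H$ is positive on all $(-1)$-curves, since these deform to the generic fibre.

By adjunction, a negative curve not in the boundary is a $(-1)$-curve or an interior $(-2)$-curve. So $H$ is admissible on any fibre where it is nonnegative on interior $(-2)$-curves.

The class of an interior $(-2)$-curve lies in $\ker\psi$. At the generic point of $P$ this kernel is $\mathbb ZL+\Xi$, which contains no class of negative square. Thus $H$ is ample there, and at the generic point of $B$.

Apply Lemma 3.1 to the components of $Y_B$. The flops change neither a neighbourhood of the double locus, nor $\psi$, nor the fibre at the generic point of $P$. By the same argument as above, $H$ is now admissible on the closed fibre $Y$.

*Step 2: the log structure.* Since $\psi(\xi_i)=0$, the class $\xi_i$ defines a line bundle $\mathcal O_i$ on $Y_B$. On each $Y_j$ with $j\ne i$, it has a section with divisor $C_{ji}$.

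The ratios of these sections form a $B^\times$-valued cocycle on the dual complex minus the open star of $i$. That space is a disjoint union of contractible spaces. After rescaling, the sections therefore glue, together with zero on $Y_i$, to a section $s_i$.

The bundle $\bigotimes\mathcal O_i$ is trivial, so we obtain a map $Y_B\to\mathfrak A_{B,0}$. It is smooth, because the $s_i$ are local equations of the components.

*Step 3: deformations are unobstructed.* Let $\Omega$ be the cotangent bundle of $Y\to\mathfrak A_{k,0}$. It has rank two and trivial determinant, and $\Omega|_{Y_i}=\Omega^1_{Y_i}(\log\partial Y_i)$. Obstructions lie in $H^2(Y,\Omega^\vee)=H^0(Y,\Omega)^\vee$.

Let $\alpha\in H^0(Y,\Omega)$. Locally $\alpha$ is a regular form plus $\sum a_i\,d\log x_i$, where $\sum d\log x_i=0$. Its residue on $Y_i$ along $C_{ij}$ is $a_j-a_i$. So the residues form a $k$-valued $1$-cocycle on the dual complex. This complex is simply connected, so the residues equal $c_j-c_i$ for constants $c_i\in k$.

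The residue sequence gives $\sum_j(c_j-c_i)[C_{ij}]=0$ in $H^1(Y_i,\Omega^1)$. Since $\operatorname{NS}(Y_i)$ is unimodular, the same relation holds in $\operatorname{NS}(Y_i)\otimes k$. In other words, $\sum c_i\xi_i=0$.

But $\Xi\cong\mathbb Z^n/\mathbb Z$ is primitive in $\bigoplus\operatorname{NS}(Y_i)$, because $\Lambda$ is free. Hence all the $c_i$ are equal, and $\alpha$ is regular on every component. It vanishes on the rational components. In type II it then vanishes successively along the chain, since a regular $1$-form on an elliptic ruled surface is determined by its restriction to a section.

Thus the deformation functor is formally smooth over $W[[t]]$. So $Y_B$ extends to a formal scheme smooth over $\mathfrak A_{B[[t]],t}$.

*Step 4: the ring $R$.* Let $f_L\in B[[t]]$ be the equation for extending $L$. If $p\mid m$ and $(m/p)L'$ is a line bundle on $Y$, let $f'$ be its equation. Otherwise put $f'=1$. Then $f'$ divides $f_L$. Put
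$$R=B[[t]]/(f_L/f').$$

By Lemma 4.1, $f_L$ defines the divisor $\{m\psi(L')=0\}$ modulo $t$. This divisor is flat over $W$ and generically reduced. On its components through $b$, the generic order of $\psi(L')$ has the form $m/p^a$. Dividing by $f'$ removes exactly those with $a>0$.

Hence $R/t=\widehat{\mathcal O}_{P,b}$, which is regular of dimension $19$. As $\dim R=20$, the ring $R$ is regular.

*Step 5: algebraization.* The bundles $L$ and $\mathcal O_i$ extend over $R$, and so does $H$. Contract the $H$-trivial curves of $Y$ to rational double points. This contraction extends to the formal family, and $H$ descends to an ample bundle.

Grothendieck's existence theorem algebraizes the contracted family. The functor of simultaneous resolutions is an algebraic space [Ar], so the formal resolution algebraizes too. So do its line bundles and sections.

Smoothness over $\mathfrak A_{R,t}$ is an open condition, so it holds everywhere by properness. The dualizing sheaf is trivial because $H^1(Y,\mathcal O)=0$. Where $t\ne0$, the fibres are K3 surfaces and the nef and big class $H$ is a positive multiple of $L$. ∎

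## 5. Covering the boundary

**Lemma 5.1.** *Let $R$ be a complete regular local $W$-algebra with residue field $k$. Let $t\neq0$ be such that $R/t$ is regular and flat over $W$. Let $\phi:\operatorname{Spec}R[1/pt]\to S$ be a map such that $\phi^*\mathbb V_\ell$ extends to a lisse sheaf over $R[1/t]$. Suppose that the generic point of $\{t=0\}$ maps into $D$.*

*Then $\phi$ extends to $\operatorname{Spec}R\to S^\Sigma$, taking $\{t\neq0\}$ into $S$ and $\{t=0\}$ into $D$.*

*Proof.* The divisor $\{t=0\}$ has generic characteristic zero. By Abhyankar's lemma [SGA1, XIII.5], every connected finite étale cover of $R[1/t]$ is obtained by adjoining a prime-to-$p$ root of $t$. So the monodromy of $\phi^*\mathbb V_\ell$ is procyclic. By (S3a) it is infinite.

Let $\Gamma$ be the normalized closure of the graph in $\operatorname{Spec}R\times S^\Sigma$, with projection $g$ to $S^\Sigma$. Apply (S3a) to traits centred at points of $\Gamma$. This shows that the preimage of the boundary is $\Gamma_0=\{t=0\}$. By Zariski's connectedness theorem, $\Gamma_0$ is connected.

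The subset $g^{-1}(D)\subset\Gamma_0$ is open and nonempty. We claim that it is closed. Otherwise some $y'\in g^{-1}(D)$ specializes to a point $y$ whose image lies on $r\ge2$ boundary branches.

In the strict henselization at $y$, choose traits centred at $y$ and above $y'$. On the first, all of $u_1,\dots,u_r$ have positive valuation. On the second, exactly one does. By (S3a), the monodromy then contains $\mathbb Z_\ell^2$, a contradiction. Thus $g(\Gamma_0)\subset D$.

The closed fibre of $\Gamma\to\operatorname{Spec}R$ is therefore finite over $D$, and contains no rational curve. By specialization, no geometric fibre contains one. Over a regular base, a rational section of a proper morphism with this property extends [GLL, Proposition 6.2]. ∎

**Proposition 5.2.** *For every $s\in D(k)$ there are a log K3 family over $(R',t)$, with $R'$ a complete regular local ring flat over $W$, and a finite surjection*
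$$\operatorname{Spec}R'\to\operatorname{Spec}\widehat{\mathcal O}_{S^\Sigma,s}.$$
*The preimage of the boundary is $\{t=0\}$. Over $\{t\ne0\}$ the family is quasi-polarized, and over $\{pt\neq 0\}$ the map is a period map.*

*Proof.* The cover $\theta$ is dominated by multiplication by an integer on $P_{\mathbb C}$. In type II we must first pass to a finite cover of the modular curve, over which the zero section lifts.

So for some finite extension $W'$ of $W$ there is a finite surjection $Q\to P$ with the following properties. The scheme $Q$ is a split torus over $W'$ in type III. In type II it is an abelian scheme over a normal integral $W'$-curve that is finite over the $j$-line. The map $Q_{\mathbb C}\to P_{\mathbb C}$ lifts to a finite surjection
$$\beta:Q_{\mathbb C}\to D_{\mathbb C},$$
defined over $W'[1/p]$.

*The map $\beta$ extends to $Q\to D$.* Let $b'\in Q(k)$ have image $b\in P(k)$, and take $R$ from Proposition 4.3. Adjoin a prime-to-$p$ root of $t$ to make $R^2f_*\mu_\ell$ constant. This gives a regular ring $R'$ with the same reduced divisor $\{t=0\}$.

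By Lemma 4.2, $L$ is primitive in characteristic zero, so the family has finitely many period maps. Each extends to a dense open subset of $\{t=0\}$, since $S^\Sigma$ is proper.

By Lemma 4.2 again, at every general $\mathbb C$-point of $\operatorname{Spec}\widehat{\mathcal O}_{Q,b'}$ one of these maps agrees with $\beta$. These points are Zariski dense in an irreducible scheme. Hence a single period map $\phi$ agrees with $\beta$ generically.

Lemma 5.1 extends $\phi$ to $\operatorname{Spec}R'$. Therefore $\beta$ extends over $\widehat{\mathcal O}_{Q,b'}$, as the composite
$$\operatorname{Spec}\widehat{\mathcal O}_{Q,b'}\to\operatorname{Spec}\widehat{\mathcal O}_{P,b}\xrightarrow{\ \phi\ }D.\tag{1}$$
By faithfully flat descent, $\beta$ is defined at $b'$.

*The extension is finite and surjective.* In type III, a morphism of split tori over $W'$ is a translate of a homomorphism. This homomorphism is an isogeny generically, hence everywhere.

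In type II, both schemes are proper over the $j$-line. So $\beta$ is proper, and being dominant it is surjective. The pullback of an ample bundle is ample on the generic fibre of the abelian scheme $Q$, hence on all its fibres. Thus $\beta$ is finite.

*Conclusion.* Choose $b'$ above $s$, and take the corresponding $R'$ and $\phi$. The fibre $\phi^{-1}(s)$ lies in $\{t=0\}$. By (1) and the finiteness of $\beta$, it consists of the closed point only. So $R'$ is finite over $\widehat{\mathcal O}_{S^\Sigma,s}$. The latter is a normal domain of dimension $20=\dim R'$, and the map on spectra is therefore surjective. ∎

## 6. Covering the interior

Let $V$ be a valuation ring over $W$, with algebraically closed fraction field of characteristic zero and residue characteristic $p$. Call $x\in S(V)$ *good* if, after extension of $V$, the pair $(X_x,L_x)$ extends to a smooth K3 family on which $L$ is nef and big.

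We do not require $L$ to remain primitive, since it can become divisible by $p$. For this reason (S2) does not apply directly.

**Proposition 6.1.** *Every point of $S(V)$ is good.*

The proof occupies this section. We use the following fact.

**(SS)** A supersingular K3 surface over $k((\pi))$ has potentially good reduction.

This is [RZS, Theorem 3] for $p\geq5$ and [BL, §5] for $p=3$. We give a proof for $p=2$ in §8.

### 6.1. The bad locus

Let $\mathcal M$ be the stack of K3 surfaces with a nef and big class of square $2d$, not necessarily primitive. As in the primitive case [Mau, §2], boundedness of the contracted models and [Ar] show that it is a Deligne–Mumford stack of finite type.

Choose an affine étale cover $N\to\mathcal M_W$ that trivializes $R^2f_*\mu_\ell$. For each component of $N_\eta$ on which $L$ is primitive, and each period map on it, take the normalization of its closure. Let $N_1$ be the disjoint union of these schemes.

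Let $N_2$ be the normalized closure of the graph of the period map in $N_1\times S^\Sigma$. It is proper and birational over $N_1$. By (S3a), it maps into $S$. By normality, $\mathbb V_q$ pulls back to primitive cohomology on all of $N_2$.

By Raynaud–Gruson flattening, there is a blow-up $S'\to S$, centred in the special fibre, such that the strict transform $N'$ of $N_2$ is flat over $S'$. Let $U'\subset S'$ be its open image. Then
$$x\text{ is good}\iff\text{the centre of }x\text{ on }S'\text{ lies in }U'.\tag{2}$$
Indeed, after extension a good point lifts to $N_1$, and then to $N'$ by properness. The converse follows from flatness.

**Lemma 6.2.** *Let $C\subset S'_k$ be an integral curve meeting $U'$. If $C$ lies over $S^{ss}$, or maps to a point of $S$, then $C\subset U'$.*

*Proof.* Choose a smooth curve $C_1\to N'$ dominating $C$. It carries a family of K3 surfaces.

Suppose this family is not supersingular. Then $C$ maps to a point of $S$, so the family has finite monodromy. On an étale cover of an open part of $C_1$, it has a primitive polarization of some degree $2d'$. By Lemma 2.1 and (S2) for $d'$, the family is isotrivial.

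So the family is supersingular or isotrivial. In either case it has potentially good reduction at every place of $C_1$.

Let $c\in C(k)$. Let $\kappa$ be an algebraic closure of the local field at a place above $c$, and $V_0\subset\kappa$ its valuation ring. By Lemma 3.1, our $\kappa$-point of $\mathcal M$ extends over $V_0$.

Let $V_1$ be the integral closure of $W(\kappa)$ in an algebraic closure of its fraction field. Since $N'$ is flat over $W$, its $\kappa$-point lifts to $V_1$.

Consider the composite valuation ring $V=V_1\times_\kappa V_0$. The two points of $\mathcal M$ lift compatibly to the affine scheme $N$, so they glue over $V$. We obtain a good point with centre $c$ on $S'$. By (2), $c\in U'$. ∎

The fibres of $S'\to S$ are connected, because $S$ is normal. By the lemma, each closed fibre is contained in $U'$ or disjoint from it. Hence $S'\smallsetminus U'$ is the preimage of a closed subset $Z\subset S_k$. A point is good exactly when its centre is outside $Z$. We must show that $Z$ is empty.

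**Lemma 6.3.** *$Z$ is proper over $k$.*

*Proof.* Otherwise some $k((\pi))$-point $z$ of $Z$ has its limit in the boundary. The valuations of $u_1,\dots,u_r$ define a rational ray. Refine $\Sigma$ so that it contains this ray. The limit is then a point $s$ of a stratum of codimension one.

By Proposition 5.2, $z$ is the image of a point of $\operatorname{Spec}R'[1/t]$. A valuation ring dominating the local ring of that point gives a good point centred at $z$. This contradicts $z\in Z$. ∎

### 6.2. Supersingular points

**Lemma 6.4.** *$Z\cap S^{ss}$ is empty.*

*Proof.* Work on one connected component of $S$. We first show that $S^{ss}$ is connected.

Choose two sections of powers of $\omega$ on $S^{\min}$ with no common zero on the boundary. Their common zero set $B\subset S_k$ is projective. Every component of $S^{ss}$ has dimension at least $19-11=8$, so it meets $B$.

The set $B\cap S_{h+1}$ is cut out in $B\cap S_h$ by a section of a power of $\omega$. By Serre vanishing, a power of this section lifts to $S^{\min}$. Thus $B\cap S^{ss}$ is cut out in $S^{\min}$ by $p$ and $13$ homogeneous equations.

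The completed section ring of $S^{\min}$ is a normal local domain of dimension $21$. Grothendieck's connectedness theorem [SGA2, XIII.2.1] says that at most $19$ equations in such a ring define a connected punctured spectrum. So $B\cap S^{ss}$ is connected, and hence so is $S^{ss}$.

Next, $S^{ss}\not\subset Z$. A supersingular K3 surface of Artin invariant one has a hyperbolic plane in its Néron–Severi lattice. It therefore has a primitive nef class of square $2d$. A lift to characteristic zero [De] gives a good point with supersingular centre.

Finally, suppose that an irreducible component of $S^{ss}$ is not contained in $Z$. Join any of its closed points to a point outside $Z$ by an integral curve, and lift this curve to $S'$. Lemma 6.2 shows that the component is disjoint from $Z$. Connectedness completes the proof. ∎

### 6.3. Points of finite height

**Lemma 6.5.** *Let $s\in S(k)\smallsetminus Z$ have finite height. Then $s$ has a lift $x\in S(W')$, with $W'$ a finite extension of $W$, such that $X_x$ has a smooth projective model with special fibre $Y$, and $p^e\operatorname{NS}(Y)$ lifts to this model for some $e$.*

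*Proof.* Take a closed point of $N_2$ above $s$. Let $n$ be its image in $N_1$, and $Y$ the corresponding surface. The fibre of $N_2\to N_1$ over $n$ is connected, and $\mathbb V_\ell$ is constant on it. By Lemma 2.1, the whole fibre maps to $s$. So every lift of $n$ gives a lift of $s$.

Let $\rho$ be the Picard rank of $Y$. Choose line bundles $E_2,\dots,E_\rho$ that form a rational basis together with $L$. The locus in $\operatorname{Spec}\widehat{\mathcal O}_{N_1,n}$ where they extend has dimension at least $20-(\rho-1)=21-\rho$.

Its characteristic $p$ part has dimension at most $20-\rho$. Indeed, it is finite over the locus in the deformation space of $Y$ where $L,E_2,\dots,E_\rho$ extend. That locus is algebraizable, and the surface at the generic point of each of its components has finite height. For such a surface over a field $\kappa$, the map $\operatorname{NS}\otimes\kappa\to H^1(\Omega^1)$ is injective [GK, Proposition 10.3]. The tangent space of the reduced component annihilates its image, which gives the bound.

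Hence the locus has a characteristic zero point. Over it, a sublattice of finite index in $\operatorname{NS}(Y)$ lifts. The index is a power of $p$, since the obstruction groups are killed by powers of $p$. ∎

We recall Kneser's neighbours. Let $q$ be an odd prime, $\mathsf H$ a unimodular $\mathbb Z_q$-lattice, and $a\subset\mathsf H/q\mathsf H$ an isotropic line. Lift a generator to $\tilde a$ with $\tilde a^2\equiv0\pmod{q^2}$. The *neighbour along $a$* is
$$\mathsf H_a=\{y\in\mathsf H: y\cdot\tilde a\equiv0\bmod q\}+\mathbb Z_q\,\tilde a/q .$$
It determines $a$. If $w\in\mathsf H$ and $w\cdot a\ne0$, then $qw$ is primitive in $\mathsf H_a$, and $\mathsf H$ is the neighbour of $\mathsf H_a$ along $qw$.

Let $q\nmid2dp\ell$, let $s\in S(k)$, and let $a$ be an isotropic line in $\mathbb V_{q,s}/q$. A Hecke correspondence at $q$ gives a point $s_a$ and a $q$-power isogeny that identifies $\mathbb V_{q,s_a}$ with the neighbour along $a$. The point $s_a$ has the same height as $s$.

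The correspondence is finite étale on both sides, so it matches lifts of $s$ with lifts of $s_a$. The integral Hodge structures of matching K3 surfaces are neighbours at $q$.

*Proof of Proposition 6.1.* Suppose that $Z\ne\emptyset$. Let $h$ be the largest height that occurs on $Z$; it is finite by Lemma 6.4. The set $Z_h=Z\cap S_h$ is proper by Lemma 6.3, and a power of $\omega$ has a nowhere vanishing section on it. So $Z_h$ is finite.

*Step 1: a neighbour outside $Z$.* Choose a finite field over which all our data and all points of $Z_h$ are defined. Enlarge it so that the Frobenius eigenvalues of the $\mathcal A_z$, for $z\in Z_h$, generate a torsion-free group $\Theta\subset\bar{\mathbb Q}^\times$.

Fix $s\in Z_h$, and let $F$ be Frobenius on $\mathbb V_{q,s}$. It is semisimple and different from $1$. Its eigenvalues lie in a finite subset of $\Theta$ that is independent of $q$. So we can choose $q\nmid2dp\ell$ with $F\not\equiv1\pmod q$.

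Since $F$ is special orthogonal of odd rank, it fixes a primitive vector $w$. An $F$-stable line modulo $q$ that is not orthogonal to $w$ is fixed pointwise. The isotropic vectors not orthogonal to $w$ span $\mathbb V_{q,s}/q$. Hence there is an isotropic line $a$ with $w\cdot a\ne0$ and $Fa\ne a$.

Suppose that $s_a\in Z_h$, and let $F_a$ be its Frobenius. The isogeny is defined over a finite field, so $F_a^n=F^n$ for some $n\geq1$. Both operators are semisimple with eigenvalues in the torsion-free group $\Theta$, so $F_a=F$. Then $F$ preserves the neighbour along $a$, hence $a$ itself. This is a contradiction. Since $s_a$ has height $h$, we conclude that $s_a\notin Z$.

*Step 2: returning to $s$.* Apply Lemma 6.5 to $s_a$. We get a smooth projective family $\mathcal Y/W'$ with special fibre $Y$.

The vector $qw$ is a Tate class on $Y$, so it lies in $\operatorname{NS}(Y)\otimes\mathbb Z_q$. Choose $\xi\in p^e\operatorname{NS}(Y)$ congruent to $qw$ modulo $q^2$. Then $\xi$ lifts to $\mathcal Y$, it is not divisible by $q$, and $2q^2\mid\xi^2$. Consider the primitive isotropic Mukai vector
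$$v=(q,\ \xi,\ \xi^2/2q).$$

Choose a $v$-generic polarization on $Y$, and scale it so that it lifts. Semistable sheaves with vector $v$ are then stable. Their moduli space $\mathcal X$ is projective over $W'$ [La]. It is smooth, because the trace identifies the obstruction to lifting a stable sheaf with the obstruction to lifting its determinant $\xi$.

By Mukai [Mu], $\mathcal X_{\mathbb C}$ is a K3 surface with Hodge lattice $v^\perp/v$. The map $(r,c,c')\mapsto c-r\xi/q$ identifies this lattice with
$$\{c\in H^2(\mathcal Y_{\mathbb C},\mathbb Z):c\cdot\xi\equiv0\bmod q\}+\mathbb Z\,\xi/q .$$
This is the neighbour along $qw$. It is therefore the Hodge lattice of $X_x$, where $x$ is the matching lift of $s$.

By the Torelli theorem, $X_x\cong\mathcal X_{\mathbb C}$. So $X_x$ has potentially good reduction, and $x$ is good by Lemma 3.1. This contradicts $s\in Z$. ∎

## 7. Proof of the main results

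Propositions 5.2 and 6.1, with (S1), give the following statement.

$(*)$ *Let $V$ be as in §6, with fraction field $\Omega$, and let $x\in S(\Omega)$. Suppose that the centre of $x$ on some $S^\Sigma$ lies in $S$ or in a stratum of codimension one. After extension of $V$, the surface $X_x$ is the generic fibre of a log K3 family over $(V,t)$. The element $t$ vanishes only at primes that map to the boundary.*

In the boundary case, choose a closed point $s$ of the stratum in the closure of the centre. Then lift the $V$-point first to $\widehat{\mathcal O}_{S^\Sigma,s}$ and next to $R'$. In the interior case, take $n=1$ and $t=1$.

*Proof of Theorem A.* We first find a log K3 family with generic fibre $X$, and with $t\ne0$, over *some* valuation ring dominating $\mathcal O$. For this step we may assume that $\mathcal O$ is complete with algebraically closed residue field, and that $X$ has a primitive polarization of degree $2d$.

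Suppose that $K$ has characteristic zero. After a finite extension, $X$ has a period point in $S(K)$. As in Lemma 6.3, we can refine $\Sigma$ so that its centre lies in $S$ or in a stratum of codimension one. Now apply $(*)$.

Suppose that $K$ has characteristic $p$. By [De], the polarized surface $X_{\bar K}$ lifts to the integral closure $V_1$ of $W(\bar K)$ in an algebraic closure of its fraction field. By (S3a), a period point $x$ of the lift lies in $S(V_1)$. Its reduction is defined over a finite extension of $K$. Choose $\Sigma$ for this reduction as before.

Apply $(*)$ to the composite valuation ring $V=V_1\times_{\bar K}\mathcal O_{\bar K}$. We obtain a log K3 family over an extension $V'$ of $V$. Let $\mathfrak p\subset V'$ be a prime above the kernel of $V\to\mathcal O_{\bar K}$. Then $t\notin\mathfrak p$.

Over $V'_{\mathfrak p}$ we now have two smooth K3 families with the same generic fibre. Their special fibres are birational by the theorem of Matsusaka–Mumford, and hence isomorphic. (To apply that theorem, descend both families to a noetherian local subring and dominate it by a discrete valuation ring.) So the family over $V'/\mathfrak p$ has generic fibre $X$, as required.

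Now return to the original ring $\mathcal O$. The family descends to a finitely generated $\mathcal O$-subalgebra $B$ of the dominating valuation ring. Its identification with $X$ descends to $B[1/a]$, for some nonzero multiple $a$ of $t$.

The scheme $\operatorname{Spec}B$ is integral and flat over $\mathcal O$, with nonempty special fibre. Since $\mathcal O$ is henselian, it has a point with values in the valuation ring $\mathcal O'$ of a finite extension of $K$, at which $a\ne0$.

This gives a log K3 family over $(\mathcal O',t)$ with generic fibre $X$. Its local equations are $x_1\cdots x_r=\pi^e$, with $r\le3$. If $e>0$, subdivide each edge of the dual complex into $e$ segments and each triangle into $e^2$ triangles. The corresponding toric modification is log étale, so it preserves the trivial dualizing sheaf. It is regular, with reduced simple normal crossing special fibre. This is a Kulikov model. ∎

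*Proof of Corollary B.* Both assertions are proved in [LM] under Assumption $(\star)$, which is Theorem A. ∎

*Proof of Corollary C.* We use the height argument of [RZS] on a Kulikov model. Its formal Brauer group is a one-dimensional formal group. On a special fibre of type III this group is $\widehat{\mathbb G}_m$, and in type II it is the formal group of the double curve [Na]. In both cases the height is at most $2$. Height cannot decrease under specialization, so the special fibre must be smooth. ∎

## 8. Proof of (SS) in characteristic 2

We follow the pattern of Shah's analysis of sextic double planes, as do [RZS] for $p\geq5$. We allow finite extensions of $K=k((\pi))$ throughout.

By [Sh], a supersingular K3 surface in characteristic $2$ is the minimal resolution of a surface $Z^2=f(x,y,z)$, with $f$ a sextic, that has only nodes. By [Ar], it suffices to find a flat proper model whose special fibre has only rational double points (RDPs).

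Only the class of $f$ modulo squares matters. Write $\equiv$ for congruence modulo squares. Stability refers to the $\mathrm{SL}_3$-module of sextics modulo squares. We use two facts.

- Every binary quartic is congruent to a multiple of $x^3y$ in suitable coordinates. Indeed, binary quartics modulo squares form the Frobenius twist of the standard representation of $\mathrm{SL}_2$.
- An isolated singularity of $Z^2=F(x,y)$ fails to be an RDP exactly when $F$ lies in $(x,y)^4$ or in $(x,y^2)^3$, modulo squares and in suitable linear coordinates [Li, §24].

*Step 1: $f$ is stable.* Otherwise all its non-square monomials have nonnegative weight for some nonzero weights $a\ge b\ge c$ of sum zero. Since the surface has only RDPs, $f$ has such monomials outside each of the ideals $(x^2)$, $(x,y)^4$ and $(x,y^2)^3$.

The first two give $a+5b\ge0$ and $b\le0$. The third shows that one of $x^2yz^3$, $xy^3z^2$, $y^5z$ has nonnegative weight, which forces $b=c$. Then $a+5b=3b<0$, a contradiction.

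*Step 2: a semistable limit.* By geometric invariant theory, we may take $f$ integral with semistable reduction $f_0$. Assume that $Z^2=f_0$ has a point worse than an RDP. Put $q=xz+y^2$.

If $f_0\in(x,y)^4$ modulo squares, it degenerates to a multiple of $z^2x^3y$. This is unstable, so the case does not occur.

Suppose that the singularities are not isolated. Then $df_0$ vanishes along an irreducible curve $g=0$. At its generic point $f_0$ is a square modulo $g^2$, so $g^2$ divides $df_0$. The Cartier isomorphism shows that $df_0/g^2$ is exact, whence $f_0\equiv g^2g'$. As $f_0\not\equiv 0$, the curve is a line or a smooth conic.

Apply the first fact to the restriction of $g'$ to this curve. We get $f_0\equiv x^2(\alpha y^3z+x\cdot\text{cubic})$ or $f_0\equiv q^2(\alpha xz+\beta xy)$.

So in all cases $f_0\in(x,y^2)^3$ modulo squares. Under the weights $(1,0,-1)$ it degenerates to $\alpha x^3z^3+\beta xzy^4$. Semistability gives $\alpha\beta\ne0$, so after scaling coordinates this limit is congruent to $q^3$. Apply the one-parameter subgroup to $f$, with a parameter of small positive valuation. We may then assume that $f_0\equiv q^3$.

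*Step 3: an optimal model.* Consider tuples $(c,a_2,a_4,a_6)$, where the $a_i$ are integral forms of degree $i$ and $|c|\le|c_0|$, such that
$$q^3+c\,a_2q^2+c^2a_4q+c^3a_6$$
lies in the $\mathrm{GL}_3$-orbit of $f$ modulo squares. Such tuples exist for a suitable $|c_0|<1$.

All sextics of this shape reduce to $q^3$, so they are semistable. The orbit of the stable point $f$ is closed in the semistable locus. The tuples therefore form a closed analytic subset of a polydisc.

The function $c$ has no zero on this affinoid, because $q^3$ is not stable. By the maximum principle for $1/c$, there is a tuple with $|c|$ minimal. It defines the flat model
$$q=cw,\qquad Z^2=w^3+a_2w^2+a_4w+a_6\qquad\text{in }\mathbb P(1,1,1,2,3).$$

The special fibre has a node at $x=y=z=0$. Elsewhere it is a surface $Z^2=F(w,s)$ over the conic $q=0$, which we parametrize by $(x,y,z)=(s^2,s,1)$.

Without changing $|c|$, we may perform the following operations.

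- Apply an automorphism of the conic, or add a square to $F$.
- Change the reductions of the $a_i$ by multiples of $q$. Each change is absorbed into the preceding coefficient, with a factor $c$.
- Translate $w$ by a quadratic form $r$. This replaces $q$ by $q+cr$, which is carried back to $q$ by an integral matrix congruent to $1$.

*Step 4: the special fibre has only RDPs.* Suppose not. We claim that these operations put $F$ in the form
$$F=w^3+\sum_{2i+j>6}\gamma_{ij}\,w^is^j.\tag{3}$$

If the bad point is isolated, move it to the origin. Since $F$ contains $w^3$, the second fact shows that $F\in(w,s^2)^3$ after a translation. Its part of weight six is congruent to $w^3+\gamma^2ws^4\equiv(w+\gamma s^2)^3$. One more translation gives (3).

If the bad point is not isolated, translate so that $F=w^3+A(s)w+B(s)$. The singular locus is $w^2=A$, $A'w=B'$. It is infinite only if $A'^2A=B'^2$. This forces $A'=0$, since otherwise $A$ would be a square, and then $B'=0$.

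So $F\equiv w^3+r^2w$ for a binary quartic $r$. Translating $w$ by a square adds that square to $r$. By the first fact we can take $r$ to be a multiple of $s^3$, which gives (3).

By (3), we may assume that the reductions of the $a_i$ contain only monomials of positive weight for $(1,0,-1)$. Substitute $(\tau x,y,\tau^{-1}z)$, with $|\tau|<1$ close to $1$. This fixes $q$ and makes all the $a_i$ reduce to zero. We can then decrease $|c|$, contradicting minimality. ∎
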